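\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}_\chi}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\begin{center}
{\large\bf THE SIXTH MOMENT OF AUTOMORPHIC $L$-FUNCTIONS\\ WITH FIXED NEBENTYPUS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the sixth moment of central $L$-values of holomorphic newforms with prime level $q$ and a single nebentypus $\chi$. For every large prime $q$, we prove the conjectured asymptotic for almost all $\chi$. In mean square over $q$ and $\chi$, we prove the full conjecture, with all lower order terms and a square-root error term. Both results are unconditional.
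\end{abstract}

\section{Introduction}

High moments of $L$-functions are usually accessible only in families that are large compared with their conductor. For newforms of prime level, sharp results on the sixth moment have required an average over the nebentypus. In this paper we show that this average can almost always be removed.

Fix an odd integer $k\geq3$. Throughout, $q$ is an odd prime and $\chi$ is an odd character modulo $q$. Let $\mathcal H_\chi$ be the basis of normalized newforms of $S_k(\Gamma_0(q),\chi)$, and let $L(f,s)=\sum_n\lambda_f(n)n^{-s}$. With $\|f\|$ the Petersson norm on $\Gamma_0(q)\backslash\mathbb H$, put
\[
\sumh_{f}\alpha_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in\mathcal H_\chi}\frac{\alpha_f}{\|f\|^2},
\qquad
\M(\chi)=\sumh_f|L(f,\half)|^6,
\qquad
\E=\frac2{\phi(q)}\sum_{\substack{\chi\,(q)\\ \chi(-1)=-1}}.
\]
Thus $\M(\chi)$ is an average over about $q$ forms, while $\E\M(\chi)$ is the sixth moment for $\Gamma_1(q)$, a family of about $q^2$ forms.

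Djankovi\'c \cite{Dj} deduced $\E\M(\chi)\ll q^\ep$ from the large sieve of Iwaniec and Li \cite{IL}. Chandee and Li \cite{CL6} found an asymptotic formula after a further short integration along the critical line. At the central point, Stucky \cite{St} proved
\begin{equation}\label{eq:Stucky}
\E\M(\chi)\ll(\log q)^9.
\end{equation}
For the parallel results on Dirichlet $L$-functions, see \cite{CIS,CLMR6}. For a single $\chi$, the spectral large sieve gives only $\M(\chi)\ll q^{1/2+\ep}$, and the subconvexity bounds of \cite{DFI,BK} lower this exponent slightly.

The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, applied to $\mathcal H_\chi$, predicts
\begin{equation}\label{eq:conj}
\M(\chi)=\mathcal P_\chi(\log q)+O(q^{-1/2+\ep}).
\end{equation}
Here $\mathcal P_\chi$ is the polynomial of degree $9$ defined in Section \ref{sec:diag}. Its leading coefficient is $(1-1/q)^9\,42\,a(\chi)/9!$, where
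\[
a(\chi)=\prod_{p\neq q}\Big(1-\frac1p\Big)^9\,\frac2\pi\int_0^\pi\Big|1-\frac{2\chi(p)^{1/2}\cos\theta}{p^{1/2}}+\frac{\chi(p)}p\Big|^{-6}\sin^2\theta\,d\theta\ \asymp\ |L(1,\chi)|^6 .
\]
Our first result holds for every prime level.

\begin{thm}\label{thm:every}
As $q\to\infty$ through the primes,
\[
\E\Big|\M(\chi)-42\,a(\chi)\frac{(\log q)^9}{9!}\Big|=o\big((\log q)^9\big).
\]
\end{thm}

Since $\E a(\chi)\ll1$, this contains \eqref{eq:Stucky}. Since $|L(1,\chi)|$ has a limiting distribution on $(0,\infty)$, it gives $\M(\chi)\sim42\,a(\chi)(\log q)^9/9!$ for all but $o(q)$ characters. It also evaluates the sixth moment over an arbitrary set of characters of positive density. Our second result is the whole of \eqref{eq:conj} in mean square.

\begin{thm}\label{thm:mean}
For every $\ep>0$,
\[
\sum_{\substack{q\leq Q\\ q\ \mathrm{prime}}}\ \sum_{\substack{\chi\,(q)\\ \chi(-1)=-1}}\big|\M(\chi)-\mathcal P_\chi(\log q)\big|^2\ll Q^{1+\ep}.
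\]
\end{thm}

An average over $q$ forms should fluctuate by about $q^{-1/2}$, so we expect the exponent $1$ to be best possible. By comparison, the eighth moment bound of Chandee and Li \cite{CL8}, together with the fourth moment and Cauchy's inequality, gives $Q^{2+\ep}$.

By Theorem \ref{thm:mean}, the sum over $\chi$ is at most $q^{2\eta}$ for all but $O(Q^{1-\eta})$ primes $q\in(Q/2,Q]$. Each harmonic weight is $\gg q^{-1-\ep}$, so we obtain the following.

\begin{cor}
Fix $0<\eta<1/4$. For all but $O(Q^{1-\eta})$ primes $q\in(Q/2,Q]$, both of the following hold.
\begin{enumerate}
\item We have $|\M(\chi)-\mathcal P_\chi(\log q)|\leq q^{-1/2+2\eta}$ for all but at most $q^{1-2\eta}$ characters $\chi$.
\item We have $\M(\chi)\ll q^\eta$ for every $\chi$, and hence $L(f,\half)\ll q^{1/6+\eta}$ for every newform $f\in S_k(\Gamma_1(q))$.
\end{enumerate}
\end{cor}

We do not prove \eqref{eq:conj} for every pair $(q,\chi)$, which would give this Weyl-type bound at every prime level. Nor do we obtain a rate of convergence in Theorem \ref{thm:every}.

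\subsection{Notation}
Implied constants may depend on $k$ and on small fixed parameters such as $\ep$ and $\eta$. The letter $C$ denotes a positive constant that may change from line to line. In ranges of summation, $n\sim N$ means $N/2<n\leq N$. For vectors, $|\cdot|$ is the maximum norm. We write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$, omitting $\Omega$ when it is $\R^6$. A star restricts a sum to primitive characters, including the trivial character modulo $1$. Gauss sums are written $\tau(\psi)$ and Ramanujan sums $c_g(n)$. In $\zeta_q$ and $L_q$, the Euler factor at $q$ is deleted.

\section{Outline of the Paper}

With six shifts inserted, the moment is a symmetric function of the shifts. Its Fourier transform in the shifts is the mean of a product of six Dirichlet polynomials, whose lengths are recorded by the dual variable $\xi$. By symmetry we need to study this transform only on half of one Weyl chamber. This replaces the approximate functional equation. We also multiply by the Vandermonde determinant of the shifts. Polynomial factors are used to cancel poles in \cite{CIS,CL6}, and ours has the further merit of respecting the full symmetry. These reductions occupy Sections \ref{sec:diag} and \ref{sec:chamber}.

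In Section \ref{sec:sieve} we take four of the $L$-functions to belong to $f$ and two to $\bar f$, which leaves one root number in the average. Petersson's formula then gives an exact identity, of the reciprocity type familiar from work of Motohashi and from \cite{BK}. It consists of four of the predicted main terms and a remainder roughly of the shape
\[
q^{-1/2}\sum_{r\sim R}\frac1r\sumstar_{\psi\,(r)}|L(\half,\psi)|^4\sum_{\substack{ab\sim X\\(a,b)=1}}\frac{\psi\bar\chi(a/b)}{\sqrt{ab}},
\]
up to unimodular factors depending on $\chi$ alone or on $\psi$ alone. On our half chamber we effectively have $R^2\leq X\leq q^2$. In exactly this range, two applications of Young's large sieve for rationals \cite{Y} lose nothing. This proves Theorem \ref{thm:mean}.

For one prime $q$, the same argument saves a power unless all six lengths are close to $q^{1/2}$. That region is thin on the logarithmic scale, so a sharp upper bound is enough to discard it, as in \cite{So}. Section \ref{sec:center} supplies the input for this bound, using the conductor lowering of \cite{IL,CL6}.

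\section{Orthogonality and the Diagonal Terms}\label{sec:diag}

Put $\gamma(s)=(2\pi)^{-s}\Gamma(\frac k2+s)/\Gamma(\frac k2)$ and $\Lambda_f(s)=q^{s/2}\gamma(s)L(f,\half+s)$. We take the following facts from \cite[Chapter 14]{IK}. We have $|\lambda_f(q)|=1$ and $\bar\lambda_f(n)=\bar\chi(n)\lambda_f(n)$ for $q\nmid n$. The functional equation is
\begin{equation}\label{eq:FE}
\Lambda_f(s)=\omega_f\Lambda_{\bar f}(-s),\qquad\omega_f=i^{-k}\tau(\chi)\bar\lambda_f(q)q^{-1/2}.
\end{equation}
Petersson's formula is
\begin{equation}\label{eq:Pet}
\sumh_f\bar\lambda_f(m)\lambda_f(n)=\delta_{m=n}+2\pi i^{-k}\sum_{c\geq1}\frac1{cq}\sum_{a\bar a\equiv1\,(cq)}\chi(a)e\Big(\frac{am+\bar an}{cq}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{cq}\Big).
\end{equation}
For $z\in\mathbb C^6$ define
\[
\M_\chi(z)=\sumh_f\bar\omega_f^{\,3}\prod_{i=1}^6\Lambda_f(z_i),\qquad
G(z)=\prod_{i=1}^6\frac{e^{z_i^2}}{\gamma(z_i)\gamma(-z_i)},\qquad
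\Delta(z)=\prod_{i<j}(z_i-z_j).
\]
Then $\M_\chi$ is entire and symmetric. Since $\bar\omega_f\Lambda_f(it)^2=|\Lambda_f(it)|^2$, it is real on $i\R^6$, and $\M_\chi(0)=\M(\chi)$. The weight $G$ is entire and positive on $i\R^6$. It has Gaussian decay in vertical strips and cancels the poles of $\gamma(\pm z_i)$.

\subsection{Products of Hecke eigenvalues}
Let $y=(y_1,\dots,y_n)$. Repeated use of the relation $\lambda_f(p^a)\lambda_f(p^b)=\sum_{d\leq a,b}\chi(p)^d\lambda_f(p^{a+b-2d})$ gives an expansion
\[
\prod_{i=1}^n\sum_{a\geq0}\lambda_f(p^a)y_i^a=\sum_{a\geq0}b_p(a;y)\lambda_f(p^a)
\]
whose coefficients are symmetric in $y$ and depend on $f$ only through $\chi(p)$. Put $B_p(Y;y)=\sum_ab_p(a;y)Y^a$.

To describe $B_p$ we use the noncrossing diagrams of classical invariant theory. Place the indices on a line in any order. A \emph{diagram} is a finite multiset of arcs $\{i,j\}$, $i\ne j$, no two of which have four distinct interlacing endpoints. An index is \emph{covered} if it lies strictly between the endpoints of some arc.

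\begin{lem}\label{lem:Hecke}
We have $B_p(Y;y)=C_p(Y;y)\prod_i(1-y_iY)^{-1}$, where
\begin{equation}\label{eq:diagrams}
C_p(Y;y)=\sum_{\mathrm{diagrams}}\ \prod_{\mathrm{arcs}\ \{i,j\}}\big(\chi(p)y_iy_j\big)\prod_{l\ \mathrm{covered}}(1-y_lY).
\end{equation}
If $y'$ is $y$ with $y_j$ deleted and $v=\chi(p)y_j$, then
\begin{equation}\label{eq:rec}
(1-y_jY)B_p(Y;y)=\frac{YB_p(Y;y')-vB_p(v;y')}{Y-v},\qquad B_p(0;y)=B_p(v;y').
\end{equation}
\end{lem}

\begin{proof}
Represent $\lambda_f(p^{a_i})$ by $a_i$ dots at the index $i$, and multiply from left to right. Record the term $d$ of the Hecke relation by joining $d$ new dots to the $d$ nearest unjoined dots at earlier indices. The outcomes correspond bijectively to diagrams with any number of unjoined dots at each uncovered index. This gives \eqref{eq:diagrams}. Multiplication by the $j$th factor sends $Y^a$ to $(1-y_jY)^{-1}\sum_{d\leq a}v^dY^{a-d}$, which gives \eqref{eq:rec}.
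\end{proof}

The series \eqref{eq:diagrams} converges whenever $|y_iy_j|<1$ for all $i\neq j$, and \eqref{eq:rec} persists there by analytic continuation.

\subsection{The main term}
Let $I\subset\{1,\dots,6\}$ have three elements. For $i\in I$ put $\nu_i=1$ and $y_i=p^{-1/2-z_i}$. For $i\notin I$ put $\nu_i=-1$ and $y_i=\bar\chi(p)p^{-1/2+z_i}$. The diagonal term attached to $I$ is
\[
Z_I(z)=\prod_{i=1}^6q^{\nu_iz_i/2}\gamma(\nu_iz_i)\prod_{p\neq q}B_p(0;y).
\]
If crossings were allowed in \eqref{eq:diagrams}, then $B_p(0;y)$ would equal $\prod_{i<j}(1-\chi(p)y_iy_j)^{-1}$. Each crossing involves four distinct indices. The product over $p$ therefore equals
\begin{equation}\label{eq:Zfactor}
A_I(z)\prod_{i\in I,\,j\notin I}\zeta_q(1+z_i-z_j)\prod_{\substack{i<j\\ i,j\in I}}L(1+z_i+z_j,\chi)\prod_{\substack{i<j\\ i,j\notin I}}L(1-z_i-z_j,\bar\chi),
\end{equation}
where $A_I$ is holomorphic and $O(1)$ as long as every sum of two or four of the numbers $\Re(\nu_iz_i)$ is at least $-1+\ep$.

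Let $P_\chi=\sum_IZ_I$. In $|\Re z|<1/4$ the function $\Delta P_\chi$ is holomorphic and antisymmetric, so $P_\chi$ is holomorphic. On $i\R^6$ it is real, because conjugation exchanges $I$ with its complement. The main term in \eqref{eq:conj} is
\[
\mathcal P_\chi(\log q)=P_\chi(0).
\]
We have left out the Euler factor at $q$, which would alter this by only $O(q^{-1+\ep})$.

\begin{lem}\label{lem:main}
Let $\mathcal L_\chi=\sup_{|\Re s-1|\leq1/10}|L(s,\chi)/s^2|^6$ and $\mathfrak m(u)=\min(\log q,1+|u|^{-1})$. Then $\E\mathcal L_\chi\ll1$. For large $q$ and $z\in i\R^6$,
\begin{gather}
GP_\chi(z)\ll\min\big(q^\ep,\ \mathcal L_\chi(\log q)^8\,\mathfrak m(z_1-z_2)\big),\label{eq:Pbound}\\
P_\chi(0)=42\,a(\chi)(\log q)^9/9!+O\big(\mathcal L_\chi(\log q)^8\big).\label{eq:Plead}
\end{gather}
\end{lem}

\begin{proof}
For $\Re s\geq7/8$, the P\'olya--Vinogradov inequality gives $L(s,\chi)=\sum_{n\leq q}\chi(n)n^{-s}+O(|s|)$. In the cube of this sum, the terms with $n\sim M\ll q^3$ have mean square $\ll(1+M/q)M^{-3/4+\ep}$. Hence $\E|L(s,\chi)|^6\ll|s|^6$, and subharmonicity gives $\E\mathcal L_\chi\ll1$.

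Choose $\rho\in[1/\log q,2/\log q]$ at distance $\gg1/\log q$ from each of the fifteen numbers $|z_i-z_j|/|i-j|$. The value $GP_\chi(z)$ is the mean of $\sum_IGZ_I$ over the circle $z'=z+u(1,2,\dots,6)$, $|u|=\rho$. On this circle $|z_i'-z_j'|\gg1/\log q+|z_i-z_j|$. For each $I$ there are $i\in I$ and $j\notin I$ with $|z_i-z_j|\geq\half|z_1-z_2|$. So \eqref{eq:Pbound} follows from \eqref{eq:Zfactor}.

When $z=0$, on the same circle we have
\[
Z_I(z')=\Big(a(\chi)+O\Big(\frac{\mathcal L_\chi}{\log q}\Big)\Big)\frac{q^{\sum\nu_iz_i'/2}}{\prod_{i\in I,j\notin I}(z_i'-z_j')}.
\]
Here we have written $\lambda_f(p^a)=\chi(p)^{a/2}\sin((a+1)\theta)/\sin\theta$ in order to express $B_p(0;y)$ as a Sato--Tate integral. The sum over $I$ of the last fraction is entire, and its value at $0$ is the unitary constant $42(\log q)^9/9!$ (see \cite{CFKRS}).
\end{proof}

\section{Reduction to a Weyl Chamber}\label{sec:chamber}

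We use the coordinates
\[
w_i=\half\sum_jz_j-z_i,\qquad\text{so that}\qquad z_i=W-w_i,\quad W=\tfrac14\sum_jw_j.
\]
For a function $\Phi(z)$ and $\xi\in\R^6$, put
\[
\widehat\Phi(\xi)=\int_{\Re w=0}\Delta(z)G(z)\Phi(z)e^{-w\cdot\xi}\,|dw|.
\]
If the contour can be moved to $\Re w=\sigma$, then Plancherel's theorem gives
\begin{equation}\label{eq:Planch}
\|\widehat\Phi\|_\Omega^2\ll\sup_{\xi\in\Omega}e^{-2\sigma\cdot\xi}\int_{\Re w=\sigma}|\Delta G\Phi|^2\,|dw|.
\end{equation}
By \eqref{eq:FE},
\begin{equation}\label{eq:42}
\M_\chi(z)=\sumh_f\bar\omega_f\Lambda_{\bar f}(-z_1)\Lambda_{\bar f}(-z_2)\prod_{j=3}^6\Lambda_f(z_j).
\end{equation}
Let $\M_\chi^\flat$ be the right side with the six Euler factors at $q$ deleted. Put $E_\chi=\M_\chi-P_\chi$ and $E_\chi^\flat=\M_\chi^\flat-P_\chi$, and let
\[
\Omega_\lambda=\{\xi\in\R^6:\ \xi_1\geq\dots\geq\xi_6,\ \ \xi_1\geq\lambda,\ \ \xi_2\geq-\lambda/2\}.
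\]
Both theorems rest on the next two propositions, which are proved in Sections \ref{sec:sieve} and \ref{sec:center}.

\begin{prop}\label{prop:sieve}
We have
\begin{equation}\label{eq:S1}
\sum_{q\sim Q}\sum_\chi\|\widehat{E^\flat_\chi}\|_{\Omega_0}^2\ll Q^{1+\ep}.
\end{equation}
Moreover, for each $q$ and $0\leq\lambda\leq\frac15\log q$,
\begin{equation}\label{eq:S2}
\E\|\widehat{E_\chi^\flat}\|_{\Omega_\lambda}\ll q^\ep e^{-\lambda/2}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:center}
There is $\delta_0\in(0,\frac15]$ such that $\E\widehat E_\chi(\xi)\ll q^{-\delta_0}$ whenever $|\xi|\leq\delta_0\log q$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
We may assume that $q$ is large. A small contour shift and the convexity bound give $\widehat E_\chi(\xi)\ll q^Ce^{-|\xi|/C}$. Hence, for any $D\geq0$,
\begin{equation}\label{eq:L1L2}
\int_{|\xi|\geq D}(1+|\xi|)^{15}|\widehat E_\chi(\xi)|\,d\xi\ll q^\ep\|\widehat E_\chi\|_{\{|\xi|\geq D\}}+q^{-10}.
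\end{equation}
If a smooth function vanishes on $z_i=z_j$, its quotient by $z_i-z_j$ is an average of a first derivative along a segment. Using this fifteen times, and then Fourier inversion, we get
\begin{equation}\label{eq:sup}
\sup_{i\R^6}|GE_\chi|\ll\int(1+|\xi|)^{15}|\widehat E_\chi(\xi)|\,d\xi\ll q^\ep\|\widehat E_\chi\|+q^{-10}.
\end{equation}

Next we compare $E_\chi$ with $E_\chi^\flat$. On $i\R^6$ the Euler factors at $q$ are $1+O(q^{-1/2})$. By H\"older's inequality,
\[
G(z)|\M_\chi(z)-\M_\chi^\flat(z)|\ll q^{-1/2}\max_i\,(G\M_\chi)(z_i,\dots,z_i).
\]
The left side is also $\ll q^Ce^{-|z|^2/2}$. Together with \eqref{eq:Pbound} and \eqref{eq:sup}, this gives
\begin{equation}\label{eq:boot}
\|\widehat E_\chi-\widehat{E_\chi^\flat}\|\ll q^{-1/2+\ep}\big(1+\|\widehat E_\chi\|\big).
\end{equation}

Since $E_\chi$ is symmetric and real on $i\R^6$, the function $|\widehat E_\chi|$ is invariant under permutations and under $\xi\mapsto-\xi$. If $|\xi|\geq2\lambda\geq0$, these symmetries move $\xi$ into $\Omega_\lambda\cup\Omega_{2\lambda}$. Indeed, we may suppose that the coordinates decrease and that $\xi_1\geq2\lambda$. If $\xi_2\geq-\lambda$, then $\xi\in\Omega_{2\lambda}$. Otherwise $(-\xi_6,\dots,-\xi_1)\in\Omega_\lambda$.

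The case $\lambda=0$ shows that $\|\widehat E_\chi\|\ll\|\widehat E_\chi\|_{\Omega_0}$. We insert \eqref{eq:boot} and absorb the small multiple of $\|\widehat E_\chi\|$ into the left side, obtaining
\begin{equation}\label{eq:absorb}
\|\widehat E_\chi\|\ll\|\widehat{E_\chi^\flat}\|_{\Omega_0}+q^{-1/2+\ep}.
\end{equation}
As $G(0)=1$, the theorem follows from \eqref{eq:sup}, \eqref{eq:absorb} and \eqref{eq:S1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
Fix $0<\delta\leq\delta_0$ and put $D=\delta\log q$. By \eqref{eq:absorb} and \eqref{eq:S2} we have $\E\|\widehat E_\chi\|\ll q^\ep$. Use the covering above with $\lambda=D/2$. Then \eqref{eq:S2}, \eqref{eq:L1L2} and \eqref{eq:boot} give
\begin{equation}\label{eq:outer}
\E\int_{|\xi|\geq D}(1+|\xi|)^{15}|\widehat E_\chi(\xi)|\,d\xi\ll q^{-\delta/4+\ep}.
\end{equation}

The first inequality in \eqref{eq:sup} applies equally to $\E E_\chi$. So \eqref{eq:outer} with $\delta=\delta_0$ and Proposition \ref{prop:center} show that $G\,\E E_\chi\ll1$ on $i\R^6$. On this space we also have
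\[
2|G\M_\chi(z)|\leq(G\M_\chi)(z_1,z_2,z_3,z_1,z_2,z_3)+(G\M_\chi)(z_4,z_5,z_6,z_4,z_5,z_6).
\]
Averaging over $\chi$ and using Lemma \ref{lem:main}, we find that
\begin{equation}\label{eq:decor}
\E|GE_\chi(z)|\ll(\log q)^8\big(\mathfrak m(z_1-z_2)+\mathfrak m(z_4-z_5)\big)\qquad(z\in i\R^6).
\end{equation}

The Taylor series of $\Delta GE_\chi$ at $0$ begins with $E_\chi(0)\Delta$, and $\Delta$ contains the monomial $w_1^5w_2^4w_3^3w_4^2w_5$. Hence $E_\chi(0)$ is an absolute constant times
\[
\int\xi_1^5\xi_2^4\xi_3^3\xi_4^2\xi_5\,\widehat E_\chi(\xi)\,d\xi.
\]
Fix a smooth compactly supported $\varphi$ equal to $1$ on $|\xi|\leq1$. By \eqref{eq:outer}, inserting $\varphi(\xi/D)$ changes this integral by $o(1)$ in mean absolute value. The Fourier transform of $\xi_1^5\xi_2^4\xi_3^3\xi_4^2\xi_5\,\varphi(\xi/D)$ is $\ll D^{21}(1+D|w|)^{-25}$, and $\Delta\ll|w|^{15}$. Therefore \eqref{eq:decor} gives
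\[
\E|E_\chi(0)|\ll D^6\int_{\Re w=0}\frac{\E|GE_\chi(z)|}{(1+D|w|)^{10}}\,|dw|+o(1)\ll\big(\delta\log(2/\delta)+o(1)\big)(\log q)^9,
\]
with implied constants independent of $\delta$. Let $q\to\infty$ and then $\delta\to0$, and apply \eqref{eq:Plead}.
\end{proof}

\section{Proof of Proposition \ref{prop:sieve}}\label{sec:sieve}

\subsection{Preliminary lemmas}
Write $\psi(a/b)=\psi(a)\bar\psi(b)$.

\begin{lem}\label{lem:Young}
Let $R,T,X\geq1$, and let $\alpha_{a,b}$ be supported on coprime positive integers with $ab\leq X$. Put $A(\psi,t)=\sum\alpha_{a,b}\psi(a/b)(a/b)^{it}$ and $\|\alpha\|^2=\sum|\alpha_{a,b}|^2$. Then
\begin{align}
\sum_{r\leq R}\sumstar_{\psi\,(r)}\int_{-T}^T|A(\psi,t)|^2dt&\ll(R^2T+X)^{1+\ep}\|\alpha\|^2,\label{eq:Y1}\\
\sum_{r\leq R}\sumstar_{\psi\,(r)}|A(\psi,0)|^2&\ll(R^2+X)^{1+\ep}\|\alpha\|^2,\label{eq:Y2}\\
\sum_{\psi\,(q)}|A(\psi,0)|^2&\ll(q+X)^{1+\ep}\|\alpha\|^2.\label{eq:Y3}
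\end{align}
\end{lem}

\begin{proof}
The first two bounds are Theorems 1.1 and 1.3 of Young \cite{Y}, after a dyadic decomposition and a translation in $t$. For the third, fix $x$ and consider the coprime pairs with $a\sim A$, $b\sim B$ and $a\equiv xb\ (q)$. Their ratios $a/b$ are $q/B^2$-separated, so there are $O(1+AB/q)$ of them. Now use orthogonality and Cauchy's inequality.
\end{proof}

\begin{lem}\label{lem:eighth}
For $R,T\geq1$,
\[
\sum_{r\leq R}\sumstar_{\psi\,(r)}\int_{-T}^T|L(\half+it,\psi)|^8dt\ll(RT)^{2+\ep}.
\]
If $r=1$ is omitted, the same holds uniformly on every line $\Re s\geq\half$.
\end{lem}

This consequence of the classical large sieve is \cite[Proposition 3.2]{CLMR8}. The last assertion follows by convexity.

\subsection{An exact formula}
For $\psi$ primitive modulo $r$, put
\[
K_\psi(s)=\frac{\gamma(s-\half)}{\gamma(\half-s)}\,\frac{\tau(\bar\psi)^2r^{2s-1}}{\phi(r)}.
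\]
This is holomorphic for $\Re s>-1$, and on each vertical line there it is $\ll(r(1+|s|))^{2\Re s-1+\ep}$.

\begin{lem}\label{lem:root}
If $q\nmid n$, then
\[
\sumh_f\bar\omega_f\lambda_f(n)=\sum_{r\geq1}\sumstar_{\psi\,(r)}\frac{\chi(r)\bar\psi(q)}{2\pi i}\int_{(-\frac{15}{16})}q^{s-\frac12}K_\psi(s)\frac{\psi(n)}{n^s}\prod_p\Big(1-\frac{\chi(p)\bar\psi(p)^2c_p(n)}{p^{1-2s}(p-1)}\Big)ds.
\]
\end{lem}

\begin{proof}
We have $\bar\omega_f\lambda_f(n)=i^k\overline{\tau(\chi)}q^{-1/2}\lambda_f(qn)$. Apply \eqref{eq:Pet} to the pair $(1,qn)$. If $q\mid c$, the substitution $a\mapsto a+c$ shows that the sum over $a$ vanishes. Otherwise that sum is $\chi(c)\tau(\chi)S(\bar q,n;c)$. Hence
\[
\sumh_f\bar\omega_f\lambda_f(n)=\frac{2\pi}{\sqrt q}\sum_{c\geq1}\frac{\chi(c)}cS(\bar q,n;c)J_{k-1}\Big(\frac{4\pi}c\sqrt{\frac nq}\Big).
\]
We insert the Mellin--Barnes integral
\[
2\pi J_{k-1}(4\pi x)=\frac1{2\pi i}\int_{(-\frac{15}{16})}\frac{\gamma(s-\half)}{\gamma(\half-s)}x^{-2s}ds.
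\]
We also expand $e(\bar qx/c)$ in characters modulo $c$. If $c=rg$, the character induced by a primitive $\psi$ modulo $r$ has Gauss sum $\mu(g)\psi(g)\tau(\psi)$. This gives
\[
S(\bar q,n;c)=\frac1{\phi(c)}\sum_{rg=c}\ \sumstar_{\psi\,(r)}\bar\psi(q)\tau(\bar\psi)^2\psi(n)\,\mu(g)\bar\psi(g)^2c_g(n).
\]
Everything converges absolutely, and summing over $g$ completes the proof.
\end{proof}

For the rest of this subsection and the next, put
\[
u_i=-z_i,\quad y_i=\bar\chi(p)p^{-1/2-u_i}\quad(i=1,2),\qquad
u_j=z_j,\quad y_j=p^{-1/2-u_j}\quad(j\geq3),
\]
and $Y=\psi(p)p^{-s}$. When all $\Re u_i\geq2$, we may expand $\M^\flat_\chi$ by the Hecke relation and apply Lemma \ref{lem:root}. Since $c_p(1)=-1$ and $c_p(p^a)=p-1$ for $a\geq1$, the result is
\begin{equation}\label{eq:exact}
\M_\chi^\flat(z)=\prod_{i=1}^6q^{u_i/2}\gamma(u_i)\sum_{r\geq1}\sumstar_{\psi\,(r)}\frac{\chi(r)\bar\psi(q)}{2\pi i}\int_{(-\frac{15}{16})}q^{s-\frac12}K_\psi(s)\prod_{p\neq q}D_p\;ds,
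\end{equation}
where $D_p=B_p(0;y)$ if $p\mid r$, and otherwise
\[
D_p=\Big(1-\frac{\chi(p)}{pY^2}\Big)B_p(Y;y)+\frac{\chi(p)}{(p-1)Y^2}B_p(0;y).
\]
Let $\mathcal A_p=D_p\prod_i(1-y_iY)$ and $\mathcal A=\prod_{p\neq q}\mathcal A_p$. Then
\begin{equation}\label{eq:Dfactor}
\prod_{p\neq q}D_p=\mathcal A\prod_{i=1}^2L(\half+u_i+s,\psi\bar\chi)\prod_{j=3}^6L_q(\half+u_j+s,\psi).
\end{equation}

\begin{lem}\label{lem:A}
Fix a small $\eta>0$, and suppose that
\[
\begin{gathered}
\Re s\leq-\eta,\qquad\Re(u_i+u_l)\geq\eta\quad(i\neq l),\\
\Re(u_i-s)\geq0\quad(i\leq2),\qquad\Re(u_j+s)\geq-\half\quad(j\geq3).
\end{gathered}
\]
Then $\mathcal A$ is holomorphic and bounded. For fixed real parts it has an expansion $\mathcal A=\sum_\iota\theta_\iota(\chi)a_\iota(\psi,s,z)$ in which $|\theta_\iota|\leq1$, the $a_\iota$ are independent of $q$ and $\chi$, and $\sum_\iota\sup|a_\iota|\ll1$.
\end{lem}

\begin{proof}
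If $p\mid r$, then $\mathcal A_p=C_p(0;y)$. Otherwise
\[
\mathcal A_p=\Big(1-\frac{\chi(p)}{pY^2}\Big)C_p(Y;y)+\frac{\chi(p)C_p(0;y)}{p-1}\Big(\frac1Y-y_1\Big)\Big(\frac1Y-y_2\Big)\prod_{j\geq3}(1-y_jY).
\]
In \eqref{eq:diagrams}, place the indices $1$ and $2$ at the two ends, so that they are never covered. Our hypotheses say that $|Y|^{-1}\leq p^{-\eta}$, that $|y_iy_l|\leq p^{-1-\eta}$, that $|y_i/Y|\leq p^{-1/2}$ for $i\leq2$, and that $|y_jY|\leq1$ for $j\geq3$. Thus $\mathcal A_p-1$ is a Laurent series in $\chi(p)$ whose coefficients have a majorant, depending only on $p$ and the real parts, with sum $O(p^{-1-\eta})$. Multiply out the product over all $p$, setting $\theta_\iota=0$ for the terms that involve the prime $q$.
\end{proof}

Let $I_j=\{3,4,5,6\}\setminus\{j\}$ and define
\[
\mathcal R=\M_\chi^\flat-\Big(1-\frac1q\Big)\sum_{j=3}^6Z_{I_j},\qquad\sigma^*=(\tfrac52,\tfrac54,0,0,0,0).
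\]

\begin{lem}\label{lem:cont}
The contour defining $\widehat{\mathcal R}$ may be moved to $\Re w=\sigma^*$. There $\mathcal R$ equals the right side of \eqref{eq:exact}, with the Euler product interpreted by \eqref{eq:Dfactor}.
\end{lem}

\begin{proof}
By Lemma \ref{lem:Hecke}, with $y'$ obtained by deleting $y_j$, the Euler product in $Z_{I_j}$ equals
\begin{equation}\label{eq:Zcont}
\prod_{p\neq q}B_p(p^{z_j-\frac12};y')=\prod_{i=1}^2L(1-z_i-z_j,\bar\chi)\prod_{l\in I_j}\zeta_q(1+z_l-z_j)\prod_{p\neq q}C_p(p^{z_j-\frac12};y').
\end{equation}
As in Lemma \ref{lem:A}, the last product converges if $\Re(u_i+u_l)>0$ for distinct $i,l\neq j$ and $\Re(z_l-z_j)>-1$ for $l\in I_j$. This region contains $\Re w=t\sigma^*$ for all $t>0$, and \eqref{eq:Zfactor} covers small $t$. The first assertion follows.

The condition $\Re w=\sigma^*$ means $\Re u=\frac1{16}(25,5,15,15,15,15)$. In \eqref{eq:exact}, decrease the real parts from $2$ to these values, keeping $\Re u_3=\dots=\Re u_6$ and keeping $z_3,\dots,z_6$ distinct. Lemma \ref{lem:A} applies throughout. The first two $L$-functions in \eqref{eq:Dfactor} are evaluated at real parts at least $9/8$ and $-1/8$. The integrand is therefore
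\[
\ll_{q,z}(r|s|)^{-9/4+\ep}\prod_{j\geq3}|L(\half+u_j+s,\psi)|.
\]
By Lemma \ref{lem:eighth}, the terms with $r>1$ converge absolutely and locally uniformly, up to and including the final position.

For $r=1$, the poles at $s=\half-z_j$, $j\geq3$, cross the contour from left to right, and their residues must be added. At such a pole $y_jY=1/p$. With $v=\chi(p)y_j$ we then have
\[
1-\frac{\chi(p)}{pY^2}=\frac{Y-v}Y,\qquad\frac{\chi(p)}{(p-1)Y^2}=\frac v{Y(1-y_jY)},
\]
so \eqref{eq:rec} gives $(1-y_jY)D_p=B_p(Y;y')$. Also $q^{s-1/2}K_1(s)=q^{-z_j}\gamma(-z_j)/\gamma(z_j)$ at the pole, and $\zeta_q$ has residue $1-1/q$. By \eqref{eq:Zcont}, the residue contributes exactly $(1-1/q)Z_{I_j}$.
\end{proof}

\subsection{Applying the large sieve}
Parametrize the contour by $s=it-W$, and put $v=u_2+s$. For $q\nmid r$, the character $\psi\bar\chi$ is primitive with Gauss sum $\psi(q)\bar\chi(r)\tau(\psi)\tau(\bar\chi)$. Its functional equation reads
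\[
L(\half+v,\psi\bar\chi)=\psi(q)\bar\chi(r)\tau(\bar\chi)q^{-1/2-v}\kappa_\psi(v)L(\half-v,\bar\psi\chi).
\]
Because $\chi$ is odd, $\kappa_\psi$ is independent of $q$ and $\chi$. It is holomorphic for $\Re v<\half$, and on vertical lines there it is $\ll(r(1+|v|))^{-\Re v}$. The factor $\psi(q)\bar\chi(r)$ cancels the factor $\chi(r)\bar\psi(q)$ in \eqref{eq:exact}. This is what separates the two families of characters.

The two $L$-functions involving $\chi$ now converge absolutely on $\Re w=\sigma^*$. Expanding them and extracting the common divisor of the two variables, we obtain
\begin{equation}\label{eq:R}
\mathcal R=\mathcal C\sum_{(a,b)=1}\frac{\bar\chi(a/b)}{a^{\frac12+w_1-2W}b^{\frac12-w_2+2W}}\sum_{r\geq1}\sumstar_{\psi\,(r)}\int_\R\mathcal E_q\,\mathcal A\,\beta(\psi,t)\,\psi(a/b)(a/b)^{-it}dt,
\end{equation}
where
\begin{align*}
\mathcal C&=\frac{\tau(\bar\chi)}{2\pi}q^{w_1-1}\zeta_q(1+w_1-w_2)\prod_{i=1}^6\gamma(u_i),\qquad
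\mathcal E_q=\mathbf 1_{q\nmid r}\prod_{j\geq3}\big(1-\psi(q)q^{-\frac12-it+w_j}\big),\\
\beta(\psi,t)&=K_\psi(s)\kappa_\psi(v)\prod_{p\mid r}(1-p^{-1-w_1+w_2})\prod_{j\geq3}L(\half+it-w_j,\psi).
\end{align*}
Note that $\beta$ is independent of $q$ and $\chi$.

Let $\mathcal R_{X,R,T}$ be the part of \eqref{eq:R} with $ab\sim X$, $r\sim R$ and $1+|t|\sim T$, where $X,R,T$ are powers of $2$. Define its transform on the contour $\Re w=\sigma^*$. These transforms sum to $\widehat{\mathcal R}$ by absolute convergence. For each piece separately, we may move $w_1$ and $w_2$ to any real parts satisfying
\begin{equation}\label{eq:range}
\sigma_1,\sigma_2>0,\qquad\sigma_1+\sigma_2<4,\qquad\sigma_2<\sigma_1+1.
\end{equation}
Indeed, $\Delta$ cancels the pole of $\mathcal C$, while $\Re s=-\frac14(\sigma_1+\sigma_2)\in(-1,0)$ and $\Re v=\half(\sigma_2-\sigma_1)<\half$. Lemma \ref{lem:A} applies because $\Re(u_i+u_l)\geq\min(\sigma_1,\sigma_2)$, $\Re(u_i-s)=\sigma_i$ for $i\leq2$, and $\Re(u_j+s)=0$ for $j\geq3$.

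In the estimates below we suppress factors $(qXRT)^\ep$, as well as powers of $1+|w|$, which $G$ absorbs. We have $\beta\ll(RT)^{-1-\sigma_2}\prod_{j\ge3}|L(\half+it-w_j,\psi)|$, so Lemma \ref{lem:eighth} gives
\[
\sum_{r\sim R}\sumstar_{\psi\,(r)}\int_{1+|t|\sim T}|\beta(\psi,t)|^2dt\ll(RT)^{-2\sigma_2}.
\]
By Lemma \ref{lem:A} and Minkowski's inequality, we may replace $\mathcal A$ by a bounded function independent of $q$ and $\chi$, and absorb it into $\beta$.

Suppose first that $\mathcal E_q$ is replaced by $1$. Then our piece has the form $\mathcal C\sum\alpha_{a,b}\bar\chi(a/b)$ with $\alpha$ independent of $q$ and $\chi$. The dual of \eqref{eq:Y1} gives
\begin{equation}\label{eq:alpha}
\|\alpha\|^2\ll X^{-1-\sigma_1+\sigma_2}(X+R^2T)(RT)^{-2\sigma_2}=:\mathcal N.
\end{equation}
By \eqref{eq:Y2},
\[
\sum_{q\sim Q}\sum_\chi\Big|\sum_{a,b}\alpha_{a,b}\bar\chi(a/b)\Big|^2\ll(Q^2+X)\mathcal N.
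\]
The remaining factor $\mathcal E_q-1$ gives sequences $\alpha^{(q)}$ that depend on $q$ but not on $\chi$. Since
\[
\sum_{q\sim Q}|\mathcal E_q-1|^2\ll\sum_{q\sim Q}(q^{-1}+\mathbf 1_{q\mid r})\ll\log2r,
\]
the dual of \eqref{eq:Y1} gives $\sum_{q\sim Q}\|\alpha^{(q)}\|^2\ll\mathcal N$. Applying \eqref{eq:Y3} for each $q$, we see that these sequences contribute only $(Q+X)\mathcal N$.

The factor $\mathcal C$ has size $q^{\sigma_1-1/2}$, and $\sigma\cdot\xi\geq0$ on $\Omega_0$. With $x_1=X/Q^2$ and $x_2=R^2T^2/X$, inequality \eqref{eq:Planch} now yields
\[
\sum_{q\sim Q}\sum_\chi\|\widehat{\mathcal R}_{X,R,T}\|_{\Omega_0}^2\ll Q\,\frac{1+x_1}{x_1^{\sigma_1}}\,\frac{1+x_2}{x_2^{\sigma_2}}.
\]
For small $\eta>0$, choose $\sigma_1=2\eta+\mathbf 1_{x_1>1}$ and $\sigma_2=\eta+\mathbf 1_{x_2>1}$. These satisfy \eqref{eq:range}, and the bound becomes $Q^{1+4\eta}(XR^2T^2)^{-\eta}$. This absorbs the suppressed powers of $XRT$ and allows us to sum over all pieces. Thus \eqref{eq:S1} holds with $\mathcal R$ in place of $E_\chi^\flat$.

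For a single $q$, take $Q=q$. We absorb $\mathcal E_q$ into $\beta$ and use \eqref{eq:alpha} and \eqref{eq:Y3}. Put $x_1'=e^{2\lambda}x_1$ and $x_2'=e^{-\lambda}x_2$. As $e^{2\lambda}\leq q$, we get
\[
\E\|\widehat{\mathcal R}_{X,R,T}\|_{\Omega_\lambda}^2\ll e^{-2\lambda\sigma_1+\lambda\sigma_2}\,\frac{q^{-1}+x_1}{x_1^{\sigma_1}}\,\frac{1+x_2}{x_2^{\sigma_2}}\leq e^{-\lambda}\,\frac{1+x_1'}{(x_1')^{\sigma_1}}\,\frac{1+x_2'}{(x_2')^{\sigma_2}}.
\]
Choosing $\sigma_1,\sigma_2$ as before, with $x_i'$ in place of $x_i$, proves \eqref{eq:S2} for $\mathcal R$.

\subsection{The remaining diagonal terms}\label{sec:rest}
The difference $E_\chi^\flat-\mathcal R$ is $-q^{-1}Z_{\{4,5,6\}}$ plus a combination, with bounded coefficients, of the $Z_I$ with $I\neq\{4,5,6\}$. The transform of the first term has norm $O(q^{-1+\ep})$.

For each other $I$, choose $i<j$ with $i\in I$ and $j\notin I$. Move the contour to $\Re w_i=\rho$ and $\Re w_j=-\rho$, where $0<\rho<\half$, leaving the other real parts at $0$. Then $\Re(\nu_iz_i)=\Re(\nu_jz_j)=-\rho$, so \eqref{eq:Zfactor} applies and the power of $q$ has size $q^{-\rho}$. Four of the six Dirichlet $L$-functions lie on the line $1-\rho$, and two lie on the line $1$. On $\Omega_\lambda$ we have $e^{-\rho(\xi_i-\xi_j)}\leq1$.

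Taking $\rho=\half-\ep$ and using \eqref{eq:Planch}, H\"older's inequality and Lemma \ref{lem:eighth}, we obtain
\[
\sum_{q\sim Q}\sum_\chi\|\widehat Z_I\|_{\Omega_0}^2\ll Q^{1+\ep}.
\]
Taking $\rho=1/10$ and using Lemma \ref{lem:main}, we obtain $\E\|\widehat Z_I\|_{\Omega_\lambda}\ll q^{-1/10}\leq e^{-\lambda/2}$. This completes the proof of Proposition \ref{prop:sieve}.

\section{Proof of Proposition \ref{prop:center}}\label{sec:center}

Let $\delta_0$ be small, let $|\xi|\leq\delta_0\log q$, and put $N=q^{1/2}$. We write $A\lesssim B$ if $A\ll q^{C\delta_0}B$ with $C$ absolute. Errors that are $O(q^{-A})$ for every $A$ are called negligible.

\subsection{Preliminary lemmas}
Call a smooth function $\Phi$ on $(0,\infty)^n$ a \emph{test function} if, for some $1\le\Theta\lesssim1$ and all $\alpha$ and $A$,
\[
\partial^\alpha\Phi(x)\ll_{\alpha,A}\Theta^{1+\alpha_1+\dots+\alpha_n}\prod_i\Big(1+\frac{x_i+x_i^{-1}}\Theta\Big)^{-A}.
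\]
Call it \emph{balanced in $(i,j)$} if $\int_0^\infty\Phi(\dots,x_iv,\dots,x_j/v,\dots)\,dv/v$ vanishes identically. The first lemma is an analogue of Wilton's bound for cusp forms.

\begin{lem}\label{lem:Wilton}
Let $\Phi$ be a balanced test function of two variables, and let $0<M_1,M_2\leq N$. Uniformly in $\theta\in\R$,
\[
\sum_{m_1,m_2}\Phi\Big(\frac{m_1}{M_1},\frac{m_2}{M_2}\Big)e(\theta m_1m_2)\lesssim N.
\]
\end{lem}

\begin{proof}
We may assume $1\leq M_1\leq M_2$, since the trivial bound suffices if some $M_i<1$. Write $\theta=j/r+\beta$ with $(j,r)=1$, $r\leq M_1$ and $|\beta|\leq1/(rM_1)$. Put $T=|\beta|M_1M_2\leq M_2/r$. Poisson summation modulo $r$ bounds the sum by
\[
\frac{M_1M_2}r\sum_{h_1,h_2}\Big|\iint\Phi(x)e\Big(\pm Tx_1x_2-\frac{h_1M_1x_1+h_2M_2x_2}r\Big)dx\Big|.
\]
The term $h=0$ vanishes because $\Phi$ is balanced. Integration by parts restricts us to $|h_i|\lesssim r(1+T)/M_i$. In particular $h_2\lesssim1$, and $\lesssim r(1+T)/M_1$ nonzero pairs remain. The integral over $x_1$ is negligible unless $|\pm Tx_2-h_1M_1/r|\lesssim1$, so each double integral is $\lesssim(1+T)^{-1}$. The total is $\lesssim M_2$.
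\end{proof}

\begin{lem}\label{lem:Weil}
If $(j,r)=1$ and $h_1h_2\neq0$, then
\[
\sum_{x_1,x_2,x_3\,(r)}e\Big(\frac{jx_1x_2x_3+h_1x_1+h_2x_2+h_3x_3}r\Big)\ll r^{3/2+\ep}|h_1h_2|^{1/2}.
\]
\end{lem}

\begin{proof}
Sum over $x_1$, and sort the remaining terms by $g=(x_2,r)$. The sum becomes
\[
r\sum_{g\mid(h_1,h_3,r)}g\,S(h_2,-\bar jh_1h_3/g^2;r/g),
\]
and Weil's bound applies.
\end{proof}

\subsection{Applying Petersson's formula}
The contour shift of Section \ref{sec:rest}, with any $i\in I$, $j\notin I$ and $\rho=1/10$, shows that $\E|\widehat Z_I(\xi)|\lesssim q^{-1/10}$ for every $I$. It remains to estimate $\E\widehat\M_\chi(\xi)$.

Take $\nu=(1,1,1,-1,-1,-1)$. Applying \eqref{eq:FE} to the last three factors and expanding the Dirichlet series gives
\[
\widehat\M_\chi(\xi)=N^{-3}\sumh_f\sum_{n_1,\dots,n_6}\lambda_f(n_1)\lambda_f(n_2)\lambda_f(n_3)\bar\lambda_f(n_4)\bar\lambda_f(n_5)\bar\lambda_f(n_6)V\Big(\frac{n_1}N,\dots,\frac{n_6}N\Big),
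\]
where
\[
V(x)=\int_{\Re w=0}\Delta(z)G(z)e^{-w\cdot\xi}\prod_{i=1}^6\gamma(\nu_iz_i)x_i^{-1/2-\nu_iz_i}\,|dw|.
\]
The integrand is entire, and $e^{-w\cdot\xi}$ merely dilates the $x_i$ by factors $q^{O(\delta_0)}$. So $V$ is a test function. If $i\ne j$ and $\nu_i=\nu_j$, the factor $z_i-z_j$ of $\Delta$ shows that $V=(x_i\partial_i-x_j\partial_j)V_1$ for another test function $V_1$. Hence $V$ is balanced in every such pair.

For three variables, Lemma \ref{lem:Hecke} gives
\[
C_p(Y;y)=(1-\chi(p)y_1y_2y_3Y)\prod_{i<j}(1-\chi(p)y_iy_j)^{-1},
\]
also when $p=q$. The sum over the $n_i$ therefore equals
\[
\sum_{\substack{d_0,\dots,d_3\\ d_0',\dots,d_3'}}\mu(d_0)\mu(d_0')\chi(d)\bar\chi(d')\sum_{m_1,\dots,m_6}\lambda_f(m)\bar\lambda_f(m')V\Big(\frac{m_1}{M_1},\dots,\frac{m_6}{M_6}\Big).
\]
Here $d=d_0d_1d_2d_3$, $m=d_0m_1m_2m_3$ and $M_i=Nd_i/d$ for $1\le i\leq3$. The quantities $d'$, $m'$ and $M_{3+i}$ are defined in the same way from the $d_i'$ and $m_4,m_5,m_6$. Note that
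\begin{equation}\label{eq:M}
N/d\leq M_i\leq N\quad(i\leq3),\qquad d_0M_1M_2M_3=N^3/d^2,
\end{equation}
and likewise for the second triple.

Apply \eqref{eq:Pet}. The terms $m=m'$ give $\widehat Z_{\{1,2,3\}}(\xi)$, apart from negligible terms in which $q$ divides some $n_i$. In the Kloosterman terms, the average over $\chi$ forces $q\nmid dd'$ and $ad\equiv\pm d'\ (q)$, which leaves at most $2c$ values of $a$. Put $\ell=cdd'$ and $x_i=m_i/M_i$. These terms contribute
\begin{equation}\label{eq:OD}
\ll N^{-5}\sum_{c,\,d_i,\,d_i'}\max_a|\mathcal S|,\qquad
\mathcal S=\sum_{m_1,\dots,m_6}V(x)\,e\Big(\frac{\bar am+am'}{cq}\Big)J_{k-1}\Big(\frac{4\pi N}\ell\sqrt{x_1\cdots x_6}\Big).
\end{equation}
Each $\ell$ occurs $O(\ell^\ep)$ times. We split the sum at $\ell=NH$, where $H=N^{1/22}$.

\subsection{The terms with $\ell>NH$}
Since $k\geq3$, the product of $(\ell/N)^2V$ and the Bessel factor is a test function, balanced in $(1,2)$ and in $(4,5)$. Apply Lemma \ref{lem:Wilton} in $m_1,m_2$ to this function and to its derivatives in the other variables. After division by $N$, the sum is a test function of $x_4,x_5$ that is still balanced. We apply the lemma again in $m_4,m_5$, and sum trivially over $m_3$ and $m_6$. This gives $\mathcal S\lesssim N^4(N/\ell)^2$. The contribution to \eqref{eq:OD} is $\lesssim H^{-1}$.

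\subsection{The terms with $\ell\leq NH$}
Here we lower the conductor as in \cite{IL,CL6}. The congruence $ad\equiv\pm d'\ (q)$ gives
\[
\frac{\bar a}{cq}=\frac jr\pm\frac d{cd'q},\qquad\frac a{cq}=\frac{j'}{r'}\pm\frac{d'}{cdq},
\]
for integers $j,j'$ and $r\mid cd'$, $r'\mid cd$. Absorb $d_0$ into $j$ and $d_0'$ into $j'$, and reduce both fractions to lowest terms. Then
\[
\mathcal S=\sum_{m_1,\dots,m_6}e\Big(\frac{jm_1m_2m_3}r+\frac{j'm_4m_5m_6}{r'}\Big)V(x)\Psi(x_1x_2x_3,x_4x_5x_6),
\]
where $\Psi(u,v)=e(\pm N(u+v)/\ell)J_{k-1}(4\pi N\sqrt{uv}/\ell)$.

Apply Poisson summation modulo $r$ in the first three variables and modulo $r'$ in the last three. Each frequency $h\in\mathbb Z^6$ contributes $M_1\cdots M_6(rr')^{-3}$, times two complete sums of the shape in Lemma \ref{lem:Weil}, times
\[
\mathcal I(h)=\int V(x)\Psi(x_1x_2x_3,x_4x_5x_6)\,e\Big(-\sum_{i\leq3}\frac{h_iM_ix_i}r-\sum_{i\geq4}\frac{h_iM_ix_i}{r'}\Big)dx.
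\]
By \eqref{eq:M} and integration by parts, we may assume that
\[
|h_i|\lesssim\frac{r(1+N/\ell)}{M_i}\ll\frac{Hr}{cd'}\leq H\quad(i\leq3),\qquad|h_i|\lesssim\frac{Hr'}{cd}\leq H\quad(i\geq4).
\]
If two of $h_1,h_2,h_3$ vanish, then $\mathcal I(h)=0$ because $V$ is balanced. The same holds for $h_4,h_5,h_6$. After relabeling, we may thus suppose $h_1h_2h_4h_5\neq0$. This forces $r\gtrsim cd'/H$ and $r'\gtrsim cd/H$.

In $\mathcal I(h)$, fix $x_1x_2$, $x_4x_5$, $x_3$ and $x_6$. Then $\Psi$ is constant and $\lesssim(\ell/N)^{1/2}$. The phase is the sum of a function of $x_1$ and a function of $x_4$, whose second derivatives are $\gtrsim M_2/r$ and $\gtrsim M_5/r'$ in absolute value. The second derivative test and \eqref{eq:M} give
\[
\mathcal I(h)\lesssim\Big(\frac\ell N\Big)^{1/2}\frac{(rr'dd')^{1/2}}N.
\]
There are $\lesssim H^6$ frequencies. By Lemma \ref{lem:Weil}, the product of the two complete sums is $\lesssim H^2(rr')^{3/2}$. Hence
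\[
\mathcal S\lesssim H^8\,\frac{N^6}{(dd')^2}\,\frac1{rr'}\,\frac{(\ell dd')^{1/2}}{N^{3/2}}\lesssim H^{10}N^{9/2}\ell^{-3/2}.
\]
The contribution to \eqref{eq:OD} is $\lesssim H^{10}N^{-1/2}=H^{-1}$.

Altogether $\E\widehat E_\chi(\xi)\ll q^{-1/44+C\delta_0}$ with $C$ absolute. Taking $\delta_0$ small enough proves Proposition \ref{prop:center}.

\end{document}
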